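\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\step}[2]{\smallskip\noindent$\bullet$~\textsc{Step #1. }\textit{#2 }}

\begin{document}
\title{\textbf{Sharp Extinction Rates for Very Fast Diffusion\\ with Generic Data and Small Exponent}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dirichlet problem for $u_t=\Delta u^m$ on a smooth bounded domain $\Omega\subset\RR^N$, below the Sobolev exponent $m_s=(N-2)/(N+2)$. In this range formal asymptotics predict that solutions focus at a point as they vanish, following a self-similar solution with anomalous exponents. We prove this prediction on every domain and for every datum in an open and dense set, provided that $m$ is below a threshold depending on the datum. No symmetry, convexity or closeness to the profile is assumed. We obtain convergence in relative error up to the boundary and the sharp rate of convergence in $L^\infty$, and we locate the extinction point and time as $m\to0$. The proof has two parts. An estimate uniform in $m$ shows that the solution is shadowed by one that starts from the characteristic function of an ellipsoid. A pinching estimate then shows that these ellipsoidal solutions become round.
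\end{abstract}

\tableofcontents

\section{Introduction}
Let $\Omega\subset\RR^N$, $N\ge3$, be a smooth bounded domain, and let $u\ge0$ solve
\begin{equation}\label{CDP}\tag{CDP}
\left\{\begin{array}{ll}
u_t=\Delta u^m&\mbox{in }\Omega\times(0,\infty),\\
u=0&\mbox{on }\partial\Omega\times(0,\infty),\\
u(\cdot,0)=u_0&\mbox{in }\Omega,
\end{array}\right.
\end{equation}
with $0<m<1$. Bounded solutions vanish identically after a finite time $T$. How they vanish depends on the position of $m$ relative to $m_s=\frac{N-2}{N+2}$. We recall the three cases.

\smallskip\noindent\textbf{Above the Sobolev exponent. }For $m>m_s$, solutions behave like $(T-t)^{1/(1-m)}$ times a stationary profile. Convergence along subsequences is due to Berryman and Holland \cite{BH}, full convergence to Feireisl and Simondon \cite{FS}, and convergence in relative error to Bonforte, Grillo and V\'azquez \cite{BGV}. Bonforte and Figalli \cite{BF} found the sharp rate on generic domains. Stronger norms, other proofs and degenerate profiles are treated in \cite{JX,Ak,CMS,AIM}.

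\smallskip\noindent\textbf{At the Sobolev exponent. }For $m=m_s$, solutions may concentrate into bubbles, and logarithmic corrections appear in the extinction rate \cite{GK,SWZ,JX2}.

\smallskip\noindent\textbf{Below the Sobolev exponent. }For $m<m_s$ there is no stationary profile in a star-shaped domain, and dimensional analysis does not determine the extinction rate.

\noindent\textit{Self-similar solutions of the second kind. }The function
\begin{equation}\label{king}
\U(x,t)=(T-t)^\alpha F(y),\qquad y=\frac{x-x_*}{(T-t)^\beta},\qquad(1-m)\alpha=1-2\beta,
\end{equation}
solves the equation in $\RR^N$ when $\Delta F^m+\alpha F-\beta y\cdot\nabla F=0$. King \cite{K} found, and Peletier and Zhang \cite{PZ} proved, that for $0<m<\frac{N-2}N$ exactly one pair $(\alpha,\beta)$ admits a positive, bounded, radial profile with $F\sim c|y|^{-(N-2)/m}$ at infinity. The profile is unique up to the scaling $F\mapsto\ell^{2/(1-m)}F(\ell\,\cdot)$. We call \eqref{king}, with any of these profiles, a \emph{King solution}. Galaktionov and Peletier \cite{GP} proved that King solutions attract fast decaying radial solutions of the Cauchy problem.

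\noindent\textit{The Dirichlet problem. }The formal analysis in \cite[Section 5]{K} points to self-similar extinction in bounded domains as well; see also \cite{GK}. This range is left open in \cite{BF}. The survey \cite{BF2} proves estimates in it and describes them as essentially the only ones available. We know of no published convergence theorem to \eqref{king} for \eqref{CDP}. The methods used for $m>m_s$ rest on an energy whose critical points are the limiting profiles, and no such energy is known for \eqref{king}.

\noindent\textit{The limit $m\to0$. }Formally $u^m$ tends to $1$ on a shrinking set and is harmonic outside it. This is the contraction of a Hele-Shaw bubble; see \cite{BF0} for the limit equation in one dimension. Such a bubble typically disappears at an extremum of the potential of the datum, and its final shape is an \emph{ellipsoid} \cite{EE,DF}. All ellipsoids occur, so the limit problem does not predict a round profile. For $m>0$ the final shape is decided by an effect that vanishes as $m\to0$ but accumulates over infinitely many scales.

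\subsection{Statement of the main result}
Let $\partial\Omega\in C^{2,\gamma}$. Denote by $G$ the Green function of $-\Delta$ in $\Omega$, by $\Gamma$ the fundamental solution, and by $w_0=\int_\Omega G(\cdot,z)u_0(z)\,dz$ the potential of the datum. Define
\[
\mathcal G:=\big\{0\le u_0\in C^\gamma(\overline\Omega)\,:\ w_0\mbox{ attains its maximum at a single point $x_0$, and }D^2w_0(x_0)<0\big\}.
\]
Let $\mathcal G'\subset\mathcal G$ consist of the data for which $D^2w_0(x_0)$ is not a multiple of the identity. The rate of convergence is the number $\lambda_m$ defined by
\begin{equation}\label{lambda}
\alpha+2\beta+\lambda_m=\min_{\phi=f(|y|)y_1y_2}\frac{m\int|\nabla\phi|^2\varrho\,dy}{\int\phi^2F^{1-m}\varrho\,dy},
\qquad\varrho=\exp\Big(-\frac\beta m\int_0^{|y|}sF^{1-m}(s)\,ds\Big).
\end{equation}
It depends only on $m$ and $N$.

\begin{thm}[Anomalous Extinction with Sharp Rate]\label{main}
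The sets $\mathcal G$ and $\mathcal G'$ are open and dense in the nonnegative cone of $C^\gamma(\overline\Omega)$. For every $u_0\in\mathcal G$ there is $m_0>0$, locally uniform in $u_0$, such that the following holds for $0<m<m_0$. Let $u$ solve \eqref{CDP} and let $T$ be its extinction time. Then $\lambda_m>0$, and there are a King solution $\U$ with extinction time $T$ and centre $x_*\in\Omega$, and constants $C,\mu>0$, such that for $t$ close to $T$
\begin{equation}\label{main1}
\|u(t)-\U(t)\|_{L^\infty(\Omega)}\le C\,(T-t)^{\alpha+\lambda_m}
\end{equation}
and
\begin{equation}\label{main2}
\left\|\frac{u^m(\cdot,t)}{\U^m(\cdot,t)}\,\frac{\Gamma(\cdot-x_*)}{G(\cdot,x_*)}-1\right\|_{L^\infty(\Omega)}\le C\,(T-t)^{\mu}.
\end{equation}
The rate in \eqref{main1} is sharp: if $u_0\in\mathcal G'$ then, after decreasing $m_0$, the reverse inequality holds with a positive constant. Finally, $x_*\to x_0$ and $T\to\max w_0$ as $m\to0$.
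\end{thm}

\begin{rem}
\begin{itemize}[leftmargin=*]\itemsep1pt
\item[(i)] \textit{Extinction rates. }It follows that $\|u(t)\|_\infty\sim c(T-t)^\alpha$ and $\|u(t)\|_1\sim c(T-t)^{\alpha+N\beta}$. Away from $x_*$ we have $u^m\sim c(T-t)^{m\alpha+(N-2)\beta}G(\cdot,x_*)$. None of these is the rate of a separable solution, even in domains such as annuli where separable solutions exist.
\item[(ii)] \textit{The slowest mode. }The error in \eqref{main1} comes from the ellipticity of the level sets. We shall see that $\lambda_m\to0$ as $m\to0$, in agreement with the Hele-Shaw picture.
\item[(iii)] \textit{What is not proved. }The threshold $m_0$ depends on how nondegenerate the maximum of $w_0$ is, through the constants $\kappa$ and $\Lambda$ of Section \ref{s2}. We do not prove that, for one fixed $m<m_s$, the conclusion holds for a dense set of data. We do not claim that the exponent $\mu$ is optimal.
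\end{itemize}
\end{rem}

In Section \ref{s2} we follow a solution from one scale to the next, uniformly in $m$. In Section \ref{s3} we show that solutions starting from an ellipsoid converge to a King solution. In Section \ref{s4} we show that a generic solution is shadowed by one of them. Section \ref{s5} concerns the relative error and the sharp rate, and Section \ref{s6} collects the pieces.

Some of the ideas are borrowed. The pinching estimate is modelled on Huisken's theorem for convex hypersurfaces \cite{Hu}. The degree argument is of the type used for blow-up profiles in \cite{MZ}. The use of Green functions together with time monotonicity to control the relative error comes from \cite[Section 4]{BF}.

\section{The dual equation and the Hele-Shaw regime}\label{s2}
\subsection{Preliminaries}
From now on we also allow $\Omega=\RR^N$, with $G=\Gamma$ and potentials that vanish at infinity. The solution is then the increasing limit of the solutions in balls, and it is unique \cite{HP}. Set
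\[
v=u^m,\qquad w(\cdot,t)=\int_\Omega G(\cdot,z)u(z,t)\,dz,\qquad\jx=(1+|x|^2)^{1/2}.
\]
We use the standard theory \cite{V,DKV,BF2}. The function $u$ is bounded, locally H\"older continuous for $t>0$, and positive and smooth before extinction. The potential $w$ is continuous up to the parabolic boundary, vanishes on $\partial\Omega$, and solves
\begin{equation}\label{dual}
w_t=-(-\Delta w)^m=-v.
\end{equation}
We also call $w$ a solution. If $w$ solves \eqref{dual}, so does $a^{-1}w(x_0+rx,t_0+\tau t)$ with $\tau=a^{1-m}r^{2m}$.

Evaluating at a touching point gives comparison with classical superharmonic sub- and supersolutions of \eqref{dual}. The difference $\eta$ of two solutions satisfies
\begin{equation}\label{lin}
\eta_t=D\Delta\eta,\qquad\mbox{with $D$ between $mu_1^{m-1}$ and $mu_2^{m-1}$.}
\end{equation}
The function $\jx^{-1/2}$ is superharmonic, hence a supersolution of \eqref{lin} for every $D$.

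By B\'enilan and Crandall \cite{BC}, $t^{-m/(1-m)}v$ is nonincreasing in $t$. Therefore, for $m\le1/2$ and $0<h\le t/2$,
\begin{gather}
\Big(1-\frac{Cmh}t\Big)\frac{w(t)-w(t+h)}h\le v(t)\le\Big(1+\frac{Cmh}t\Big)\frac{w(t-h)-w(t)}h,\label{BC1}\\
(1-m)\,t\,v(t)\le w_0-w(t),\qquad w(t)\le(T-t)(T/t)^{\frac m{1-m}}v(t).\label{BC2}
\end{gather}
We use the De Giorgi--Nash and Schauder estimates locally in space and up to the initial time \cite[Chapters III, IV]{LSU}. Decreasing $\gamma$, we assume that $\gamma\le1/2$ and that $\gamma$ is below the De Giorgi--Nash exponent for coefficients in $[1/2,2]$.

\subsection{Ellipsoids and the norm}
For an ellipsoid $E=\{Q\le1\}$, $Q(x)=\sum x_i^2/a_i^2$, we have the classical formula
\begin{equation}\label{ell}
\Gamma*\chi_E(x)=\frac{a_1\cdots a_N}4\int_0^\infty\Big(1-\sum_i\frac{x_i^2}{a_i^2+s}\Big)_+\frac{ds}{\prod_i(a_i^2+s)^{1/2}}.
\end{equation}
Fix $\kappa>0$. Let $\mathcal K$ be the set of symmetric matrices with $\operatorname{tr}\HH=1$ and $\HH\ge\kappa I$, and put $q_\HH=1-\frac12x\cdot\HH x$. For each $\HH\in\mathcal K$ there is a centred ellipsoid $E=E_\HH$ whose potential $\W_\HH=\Gamma*\chi_E$ equals $q_\HH$ on $E$ \cite{Di,DF}.

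By \eqref{ell}, $\W_\HH\ge q_\HH$ everywhere. Since $\W_\HH$ is harmonic outside $E$, it is the least nonnegative superharmonic majorant of $q_\HH$. In particular
\begin{equation}\label{Lip}
|\W_\HH-\W_{\HH'}|\le C|\HH-\HH'|\jx^{2-N}.
\end{equation}
The same bound holds for the least majorants of any two quadratic polynomials close to $q_\HH$. Since $E\subset\{q_\HH\ge0\}$ and $\W_\HH(0)=1$, the axes of $E$ are bounded above and below in terms of $\kappa$. Fix $\rho\le1$ with $B_{8\rho}\subset E_\HH$ for all $\HH\in\mathcal K$.

The shrinking Hele-Shaw bubble has potential $\W^\sigma=\sigma\W_\HH(\cdot/\sqrt\sigma)$, which equals $q_\HH-1+\sigma$ on $\sqrt\sigma E$. We have $\partial_\sigma\W^\sigma=\mathsf V(\cdot/\sqrt\sigma)$, where $\mathsf V=\W_\HH-\frac12x\cdot\nabla\W_\HH$. The function $\mathsf V$ equals $1$ on $E$, is harmonic outside $E$, and vanishes at infinity.

For a function $\eta$ on $\Omega$ we write
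\[
J\eta=(\eta(0),\nabla\eta(0),D^2\eta(0)),\qquad\|\eta\|=\sup_\Omega\jx^{1/2}|\eta|+\|\eta\|_{C^{2,\gamma}(B_\rho)},
\]
and we measure jets with the Euclidean norm. Given $\Lambda\ge1/\rho$ and $\HH\in\mathcal K$, we say that a potential $w_0$ satisfies (H) if $B_{1/\Lambda}\subset\Omega$ and
\begin{equation}\label{H}\tag{H}
\begin{gathered}
w_0\le\Lambda\jx^{-1/2},\qquad w_0\le1+\ep-\Lambda^{-1}\min\{|x|^2,1\},\\
\|w_0\|_{C^{2,\gamma}(B_{1/\Lambda})}\le\Lambda,\qquad|J(w_0-q_\HH)|\le\ep.
\end{gathered}
\end{equation}

\subsection{From one scale to the next}
For $\theta\in(0,1)$ set $\R w=\theta^{-1}w(\sqrt\theta\,\cdot,1-\theta)$. The corresponding scaling of jets is $\mathsf L=\operatorname{diag}(\theta^{-1},\theta^{-1/2},1)$, and $|\mathsf LJ|\ge|J|$. The next result says that one step almost acts as $\mathsf L$ on jets, and contracts everything else.

\begin{prop}[One step]\label{onestep}
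There are $C,\theta_0>0$, depending only on $N,\gamma,\kappa,\Lambda$, with the following property. For $\theta\in(0,\theta_0]$ and $\delta>0$ there is $\ep_0>0$, locally uniform in $\theta$, such that if $m,\ep\le\ep_0$ and $w_0$ satisfies \eqref{H}, then:
\begin{itemize}[leftmargin=*]\itemsep1pt
\item[(a)] $\|\R w-\W_\HH\|\le C\theta^{\gamma/2}$, \ $|J(\R w-q_\HH)|\le\delta$, \ and \ $\R w\le C\jx^{2-N}$.
\item[(b)] If $\|u_0\|_{C^{1,\gamma}(B_{1/\Lambda})}\le\Lambda$, then $\|\R w-q_\HH\|_{C^{3,\gamma}(B_\rho)}\le C\theta^{\gamma/2}$.
\item[(c)] Let $w'$ be a solution in $\RR^N$ whose datum satisfies \eqref{H} with the same $\HH$. Set $\eta=w-w'$ and $\mathsf b=\sup_{\partial\Omega}\jx^{1/2}w_0'$, with $\mathsf b=0$ if $\Omega=\RR^N$. Then
\[
|J\R\eta-\mathsf LJ\eta_0|\le\delta\|\eta_0\|,\qquad
\|\R\eta\|\le C|\mathsf LJ\eta_0|+C\theta^{\gamma/2}\|\eta_0\|+C\theta^{-2}\mathsf b.
\]
\end{itemize}
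The norms on the left-hand sides may be computed with $B_{2\rho}$ in place of $B_\rho$.
\end{prop}

\begin{proof}
Write $\sigma=1-t$. Choose $A$ so that $\Delta Q-A|\nabla Q|^2\le-1$ on $\{Q\ge1/2\}$. Then choose $d\in(0,1/8)$ so that
\begin{equation}\label{phi}
\varphi(s):=1-e^{-A(s-1+2d)}\quad\mbox{satisfies}\quad s\varphi'\ge2\varphi\quad\mbox{for }|s-1|\le d.
\end{equation}
Below, $\sigma_0$ is small in terms of $N,\gamma,\kappa,\Lambda$, and $\theta_0=\sigma_0/4$. The symbol $o(1)$ refers to the limit $m,\ep\to0$ with $\theta$ fixed. Only constants written $C_\theta$ depend on $\theta$.

\step1{Comparison with the Hele-Shaw bubble.}Let $\theta/2\le\sigma\le2\sigma_0$. The sets $\{w_0\ge t\}$ and $2\sqrt\sigma E$ lie in $B_{C\sqrt\sigma}$, and there $|w_0-q_\HH|\le e:=C\sigma^{1+\gamma/2}$. Hence $\W^{\sigma+e}\ge w_0-t$ in $\Omega$. On $(\Omega\cap B_{1/m})\times[0,t]$ consider
\[
\overline w(x,t')=\W^{\sigma+e}(x)+t-t'+\Lambda\sqrt m\,(2-m^2|x|^2)+3m\log(1/m)\,t'.
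\]
We have $-\Delta\overline w\ge m^3$ and $m^{3m}\ge1-3m\log(1/m)$, so $\overline w$ is a supersolution (mollify the first term). It lies above $w$ on the parabolic boundary, because $w\le w_0\le\Lambda\sqrt m$ for $|x|\ge1/m$. Thus
\begin{equation}\label{up}
w(\cdot,t')\le\W^{\sigma+e}+t-t'+o(1)\qquad\mbox{for }0\le t'\le t.
\end{equation}
For $|x_1|\le1/(2\Lambda)$, the function $w_0-8\Lambda^2|x-x_1|^2-(1+Cm)t$ is a subsolution in $B_{1/\Lambda}$, and it is nonpositive on the boundary. Hence
\begin{equation}\label{low}
w\ge w_0-t-Cmt\qquad\mbox{in }B_{1/(2\Lambda)},\mbox{ for all }t\ge0.
\end{equation}
In particular $w\ge\W^{\sigma-2e}$ on $\sqrt{\sigma-2e}\,E$. Since $w$ is superharmonic and $\W^\sigma\le C\sigma^{N/2}$ on $\partial\Omega$, we get $w\ge\W^{\sigma-2e}-C\sigma^{N/2}$ in $\Omega$. As $0\le\mathsf V\le1$, we conclude that
\begin{equation}\label{HS}
|w(\cdot,t)-\W^\sigma|\le C\sigma^{1+\gamma/2}\qquad\mbox{in $\Omega$, for }\theta/2\le\sigma\le2\sigma_0.
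\end{equation}

\step2{Outside the bubble diffusion is fast.}Let $\mathcal F=\{Q(x)\ge(1+d)\sigma,\ \theta\le\sigma\le\sigma_0\}$. We have $\mathsf V\le1-c$ on $\{Q\ge1+d/4\}$. So \eqref{BC1} with $h=d\sigma/2$, together with \eqref{HS}, gives $v\le1-c/2$ in $\mathcal F$ if $\sigma_0$ is small. Also $v\le C\jx^{-1/2}$ there, by \eqref{BC2}. Raising to the power $1/m$, we find
\begin{equation}\label{fast}
u\le o(1)\jx^{-N-1}\qquad\mbox{and}\qquad\jx^2\le o(1)\,mu^{m-1}\qquad\mbox{in }\mathcal F.
\end{equation}

\step3{Inside the bubble diffusion is slow.}Let $\mathcal Z_d=\{Q(x)\le(1-d)\min\{\sigma,\sigma_0\},\ \theta\le\sigma\le1\}$. Take $\sigma_1\in[\theta,\sigma_0]$ and $x_1$ with $Q(x_1)\le(1-d/4)\sigma_1$. Put $\sigma_2=(1-d/8)\sigma_1$ and $t_2=1-\sigma_2$. A ball $B$ of radius $c\sqrt{\sigma_1}$ about $x_1$ lies in $\sqrt{\sigma_2}E$, and $3/4\le u_0\le5/4$ on $B$. By \eqref{up} at time $t_2$, we have $w\le w_0-t+C\sigma_1^{1+\gamma/2}$ on $B\times[0,t_2]$.

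For small $\sigma_0$, the supersolution $w_0-t+|x-x_1|^2/(4N)+Cmt$ is therefore above $w$ on the parabolic boundary of this cylinder. With \eqref{low}, this gives
\begin{equation}\label{frozen}
|w(x_1,t)-w_0(x_1)+t|\le Cmt\qquad\mbox{for }0\le t\le t_2.
\end{equation}
Use \eqref{BC2} for an upper bound on $v$, and \eqref{BC1} with $h=\min\{t/2,d\sigma_1/8\}$ for a lower bound. We obtain $|v-1|\le C_\theta m$, hence $1/C_\theta\le u\le C_\theta$, in $\mathcal Z_{d/4}$.

In the time variable $mt$, the equation for $u$ is then uniformly parabolic in divergence form, on an interval of length at most $m$. H\"older continuity up to the initial time yields
\begin{equation}\label{frozen2}
|u-u_0|=o(1)\qquad\mbox{in }\mathcal Z_{d/2}.
\end{equation}

\step4{Proof of (a) and (b).}Set $\tilde u(x,s)=u(\sqrt\theta x,\theta s/m)$ for $x\in B_{5\rho}$ and $0\le s\le s_1:=m(1-\theta)/\theta$. Note that $s_1=o(1)$, and that $\tilde u_s=\operatorname{div}(\tilde u^{m-1}\nabla\tilde u)$. By \eqref{H} and \eqref{frozen2}, both $\sup|\tilde u-1|$ and the $C^\gamma$ norm of $\tilde u(\cdot,0)-1$ are at most $C\theta^{\gamma/2}$. The De Giorgi--Nash estimate now has a constant independent of $\theta$, and it gives
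\begin{equation}\label{holder}
\|\tilde u-1\|_{C^{\gamma,\gamma/2}(B_{4\rho}\times[0,s_1])}\le C\theta^{\gamma/2}.
\end{equation}
Elliptic Schauder estimates and \eqref{HS} give $\|\R w-q_\HH\|_{C^{2,\gamma}(B_{2\rho})}\le C\theta^{\gamma/2}$. Interpolating with \eqref{frozen} gives $J(\R w-q_\HH)=o(1)$. Under the hypothesis of (b), the Schauder estimate for equations in divergence form improves \eqref{holder} to a $C^{1,\gamma}(B_{3\rho})$ bound, and (b) follows.

Outside $2\sqrt\theta E$, the Laplacian of $w(\cdot,1-\theta)-\W^\theta$ is controlled by \eqref{fast}. This difference is $O(\theta^{1+\gamma/2})$ on the inner boundary, and it is at most $C\theta^{5/4}(\sqrt\theta/|x|)^{1/2}$ in absolute value on $\partial\Omega$. Comparison with a multiple of $|x|^{-1/2}$ gives the weighted bound in (a). Comparison of $w$ with a multiple of $|x|^{2-N}-c\sqrt\theta\,|x|^{1-N}$ gives the last bound in (a).

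\step5{Proof of (c).}Since $w'\le w_0'$ on $\partial\Omega$, the maximum principle gives $|\eta|\le\|\eta_0\|\jx^{-1/2}$. In $\mathcal Z_{d/2}$ we have $D\le2m$. On balls of radius $c\sqrt\theta$, compare $\eta$ with
\[
\eta_0(x_1)+\nabla\eta_0(x_1)\cdot(x-x_1)\pm C_\theta\|\eta_0\|\big(|x-x_1|^2+4Nmt\big).
\]
This gives $|\eta-\eta_0|\le o(1)\|\eta_0\|$ in $\mathcal Z_d$. Set $\mathsf n=|\mathsf LJ\eta_0|+\theta^{\gamma/2}\|\eta_0\|$ and $k=1+\gamma/2$. By Taylor's formula,
\begin{equation}\label{inner}
|\eta|\le C\,\mathsf n\,\theta^{-\gamma/2}\sigma^k\qquad\mbox{in }\mathcal Z_d.
\end{equation}

In the region $\{Q\ge(1-d)\sigma,\ \theta\le\sigma\le\sigma_0\}$ we use the barrier
\[
\Psi=\sigma^k\min\big\{\varphi(Q/\sigma),\ C'(\sqrt\sigma/|x|)^{1/2}\big\},
\]
where $C'$ is so large that the second entry exceeds $1$ for $Q\le2\sigma$. Both entries are strictly superharmonic, and $Q/\sigma$ is bounded where the first one is active. In the layer $|Q/\sigma-1|\le d$ we know nothing about $D$, but there $\Psi_t=\sigma^{k-1}(s\varphi'-k\varphi)\ge0$ by \eqref{phi}, with $s=Q/\sigma$. In $\mathcal F$, the term $-D\Delta\Psi$ dominates $|\Psi_t|$ by \eqref{fast}. So $\Psi$ is a supersolution of \eqref{lin}.

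The function $C\mathsf n\,\theta^{-\gamma/2}\Psi+\mathsf b\jx^{-1/2}$ dominates $|\eta|$ at $\sigma=\sigma_0$ and on $\partial\Omega$. By \eqref{inner} it also does so on $\{Q=(1-d)\sigma\}$. The maximum principle and \eqref{inner} give
\[
|\R\eta|\le C(\mathsf n+\theta^{-2}\mathsf b)\jx^{-1/2}.
\]

Finally, $\tilde\eta(x,s)=\theta^{-1}\eta(\sqrt\theta x,\theta s/m)$ solves $\tilde\eta_s=(D/m)\Delta\tilde\eta$ in $B_{4\rho}\times[0,s_1]$. The coefficient is close to $1$ and H\"older continuous by \eqref{holder}. The supremum of $|\tilde\eta|$ and the $C^{2,\gamma}$ norm of $\tilde\eta(\cdot,0)$ are at most $C\mathsf n$. Schauder's estimate bounds $\tilde\eta$ by $C\mathsf n$ in $C^{2+\gamma,1+\gamma/2}(B_{2\rho}\times[0,s_1])$. This completes the second inequality in (c). The first follows because $J\tilde\eta(\cdot,0)=\mathsf LJ\eta_0$ and $s_1=o(1)$.
\end{proof}

\section{Ellipsoidal solutions}\label{s3}
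Proposition \ref{onestep} allows the matrix $\HH$ to change by $o(1)$ at each step, and these changes could add up. We now exhibit a family of solutions for which they are controlled. An \emph{ellipsoidal solution} is the solution $S$ of \eqref{dual} in $\RR^N$ with datum $\W_\HH$. We use the principal axes of $E_\HH$ as coordinates.

\subsection{The pinching estimate}
By uniqueness and reflection, $u=-\Delta S$ is even and nonincreasing in each $|x_i|$. Let $L=\partial_t-D\Delta$ with $D=mu^{m-1}$, and let subscripts on $S$ and $u$ denote derivatives. For $i\ne j$ set
\[
g_i=-S_i/x_i,\qquad P=x_ix_jg_i,\qquad\Theta=x_ix_j(g_j-g_i)=x_jS_i-x_iS_j.
\]
Differentiating \eqref{dual} gives $LS_i=0$ and
\begin{equation}\label{ident}
LS_{ij}=m(1-m)u^{m-2}u_iu_j,\qquad LP=2DS_{ij},\qquad L\Theta=0.
\end{equation}
The functions $S_{ij}$, $P$ and $\Theta$ vanish on the boundary of the quadrant $\{x_i>0,\ x_j>0\}$. We measure the anisotropy by
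\[
\mathsf s(t)=\max_{i\ne j}\ \sup_x|g_j/g_i-1|.
\]

\begin{lem}[Pinching is preserved]\label{pinch}
Assume that the axes of $E_\HH$ satisfy $a_i^2\le Ka_j^2$ for all $i,j$. Then $S_{ij}\ge0$ in the quadrant, $\mathsf s$ is nonincreasing, and $\mathsf s\le K-1$.
\end{lem}

\begin{proof}
By \eqref{ell}, at $t=0$ we have
\begin{equation}\label{g0}
g_i=\frac{a_1\cdots a_N}2\int_{s(x)}^\infty\frac{ds}{(a_i^2+s)\prod_l(a_l^2+s)^{1/2}},
\end{equation}
where $s(x)\ge0$ is nondecreasing in each $|x_l|$. Hence $S_{ij}\ge0$ in the quadrant and $\mathsf s\le K-1$ at $t=0$.

To propagate the sign, replace $\chi_E$ by $\epsilon+f_\epsilon(Q)$, where $f_\epsilon\to\chi_{[0,1]}$ is smooth, nonincreasing and compactly supported. The equation becomes uniformly parabolic, and $u^\epsilon-\epsilon$ decays rapidly with its derivatives. The function $S^\epsilon=\Gamma*(u^\epsilon-\epsilon)$ solves $S^\epsilon_t=\epsilon^m-(u^\epsilon)^m$, so it satisfies \eqref{ident}. Since $f_\epsilon(Q)$ is a superposition of characteristic functions of dilates of $E$, we have $S^\epsilon_{ij}\ge0$ initially. Since $u^\epsilon_iu^\epsilon_j\ge0$ in the quadrant, this sign persists. By the $L^1_{\rm loc}$ stability of \cite{HP}, $u^\epsilon\to u$. Hence $S^\epsilon\to S$ locally, and $S_{ij}\ge0$.

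Thus $P$ is a supersolution and $\Theta$ is a solution. Both are continuous up to $t=0$ and vanish at infinity. So every inequality $|\Theta|\le cP$ is preserved.
\end{proof}

\subsection{Iterating the step}\label{s32}
Fix $K>1$ and take $\kappa=1/(NK)$. Choose $\ep_1>0$ and $\Lambda$ so that every potential with
\[
\|w_0-\W_\HH\|\le2\ep_1\qquad\mbox{and}\qquad|J(w_0-q_\HH)|\le\ep/3
\]
satisfies \eqref{H}. Then fix $\theta\le\min\{\theta_0,1/64\}$ so that $C\theta^{\gamma/2}\le\min\{\ep_1/4,1/32\}$ in Proposition \ref{onestep}. From now on $\delta$ can be made as small as we need by decreasing $m$ and $\ep$.

Let $\X$ be the set of potentials in $\RR^N$ whose density is even and nonincreasing in each $|x_i|$, and which satisfy, for some $\HH\in\mathcal K$,
\[
Jw=Jq_\HH,\qquad\|w-\W_\HH\|+\|w-q_\HH\|_{C^{3,\gamma}(B_\rho)}\le\ep_1.
\]
For $w_0\in\X$ define the \emph{normalized step}
\[
\M w_0=a^{-1}w(r\,\cdot,1-\theta),\qquad a=w(0,1-\theta),\qquad r^2=a/u(0,1-\theta).
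\]
Thus $\M w_0$ has value $1$ and Laplacian $-1$ at the origin. By Proposition \ref{onestep}(a), $a/\theta$ and $r^2/\theta$ tend to $1$ as $m\to0$. By (a), (b) and \eqref{Lip}, $\M w_0\in\X$ as soon as the matrix $-D^2\M w_0(0)$ belongs to $\mathcal K$.

This condition holds for radial data. By Lemma \ref{pinch}, it also holds at every step for an ellipsoidal solution with $a_i^2\le Ka_j^2$. We only consider such ellipsoidal solutions. Each has times $t_k$, amplitudes $\mathsf a_k$ and radii $r_k$ such that
\[
S^k(x,t):=\mathsf a_k^{-1}S(r_kx,t_k+\tau_kt),\qquad\tau_k=\mathsf a_k^{1-m}r_k^{2m},\qquad t_{k+1}=t_k+(1-\theta)\tau_k,
\]
satisfies $S^k(\cdot,0)=\M^k\W_\HH\in\X$. We call this the \emph{$k$-th frame}, and we set $\HH_k=-D^2S^k(0,0)$. Since $\tau_{k+1}\le2\theta\tau_k$, the extinction time of $S^k$ is at most $2$.

Now let $w_0'\in\X$, and let $w_0$ satisfy \eqref{H} with the same matrix. Put $\eta=w_0-w_0'$, and let $\eta^+$ be the difference of the two solutions after one step, both rescaled with the factors $a,r$ of $w'$. Proposition \ref{onestep}(c) becomes
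\begin{equation}\label{cone}
|J\eta^+-\mathsf LJ\eta|\le\delta\|\eta\|,\qquad
\|\eta^+\|\le C_1|J\eta^+|+\tfrac18\|\eta\|+C_1\theta^{-2}\mathsf b,
\end{equation}
where $C_1$ does not depend on $m$ or $\delta$.

\subsection{The King solution as a fixed point}
\begin{lem}[Contraction]\label{contr}
Let $w_0,w_0'\in\X$, with $w_0$ radial, and assume that the matrix $\HH'$ of $w_0'$ is close to $I/N$. Then
\[
\|\M w_0-\M w_0'\|\le\tfrac14\|w_0-w_0'\|+C|\HH'-I/N|,
\]
and the factors $a,r$ of the two steps differ by at most $C\|w_0-w_0'\|$.
\end{lem}

\begin{proof}
Here $J\eta$ is a traceless Hessian of size $|\HH'-I/N|$, and $\mathsf LJ\eta=J\eta$. By \eqref{cone}, the radial function $\tilde w=\M w_0'+\eta^+$ has value $1+O(\delta\|\eta\|)$ and Laplacian $-1+O(\delta\|\eta\|)$ at the origin. So $\M w_0$ is obtained from $\tilde w$ by a multiplication and a dilation with factors $1+O(\delta\|\eta\|)$.

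The function $\tilde w$ is bounded in $C^{3,\gamma}$ near $\overline{B_\rho}$. Being radial, positive and superharmonic, it satisfies $|x\cdot\nabla\tilde w|\le(N-2)\tilde w$. Hence $\|\M w_0-\tilde w\|\le C\delta\|\eta\|$, and \eqref{cone} concludes the proof.
\end{proof}

\begin{lem}\label{fixed}
The map $\M$ has a unique radial fixed point $\W_*\in\X$. The solution starting from it is the potential of a King solution. Moreover $\beta\to1/2$ and $\alpha\to0$ as $m\to0$.
\end{lem}

\begin{proof}
The radial elements of $\X$ form a complete metric space, on which $\M$ is a contraction. The same is true of the map $\M_{\theta'}$ defined with any $\theta'\in[\theta/2,\theta]$. Call its fixed point $\W_{*,\theta'}$.

Let $w$ be the solution starting from $\W_*$. At each time, normalize it to have value $1$ and Laplacian $-1$ at the origin, and use $-\log w(0,t)$ as a new time. By scaling, this gives an orbit of an autonomous semiflow, and the orbit is periodic.

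The iterates $\M_{\theta'}^k\W_*$ lie on this orbit, and so does their limit $\W_{*,\theta'}$. Hence the duration of the step $\M_{\theta'}$ at $\W_{*,\theta'}$, measured in the new time, is a period of the orbit. This duration is continuous in $\theta'$, by compactness of the orbit and uniqueness of the fixed points. It equals $-\log\theta'+o(1)$, so it is not constant. An orbit with an interval of periods is a point.

Therefore $w=A(t)\W_*(x/R(t))$, with $R$ a power of $A$. Evaluating \eqref{dual} at $x=0$ shows that $A$ is a power of $T-t$, so $-\Delta w$ has the form \eqref{king}. The profile is radial and bounded. Since $\W_*\asymp\jx^{2-N}$, \eqref{BC2} gives $F\asymp\jy^{-(N-2)/m}$. Then $F$ is integrable, and \eqref{dual} gives $F\sim c|y|^{-(N-2)/m}$. So we have a King solution. The limits of $\alpha,\beta$ follow from $a/\theta\to1$ and $r^2/\theta\to1$.
\end{proof}

From now on we write
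\[
\sigma=T-t,\qquad\vartheta=\alpha+2\beta=1+m\alpha,\qquad w_*=\Gamma*\U,
\]
so that $w_*\asymp\sigma^\vartheta\jy^{2-N}$ and $\partial_tw_*=-\U^m$. We denote by $a_*,r_*$ the factors of the step at $\W_*$, and we set $\tau_*=a_*^{1-m}r_*^{2m}$. Note that $\tau_*\to\theta$ as $m\to0$.

\subsection{Ellipsoids become round}
In this subsection constants may depend on $m$, but not on $k$.

\begin{lem}[Pinching improves]\label{round}
There is $c>0$ such that $\mathsf s(t_{k+1})\le(1-c)\mathsf s(t_k)$. In particular $\HH_k\to I/N$ geometrically.
\end{lem}

\begin{proof}
We work in the $k$-th frame and write $S$ for $S^k$. For $0\le t\le1-\theta$ we have $S\asymp\jx^{2-N}$: the upper bound comes from Proposition \ref{onestep}(a), and the lower bound from \eqref{low} and superharmonicity. By \eqref{BC2}, $u\asymp\jx^{-(N-2)/m}$ for $t\ge1/4$. In particular $D\ge c\jx^2$.

The equation is uniformly parabolic on cylinders of radius $\jx/4$ and height $c\jx^2u^{1-m}$. Hence derivatives of $u$ of order $l$ are $O(\jx^{-l}u)$ for $t\ge1/2$. Since $u$ is even,
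\begin{equation}\label{far}
S=M(t)\Gamma+O(|x|^{-N})\qquad\mbox{as }|x|\to\infty,\qquad M(t)\asymp1,
\end{equation}
and this expansion may be differentiated. As $S$ is even in each variable, it follows that $g_i\le C\jx^{-N}$, and that $S_{ij}/(x_ix_j)\ge c|x|^{-N-2}$ for large $|x|$.

Regard $x_i$ and $x_j$ as radial variables in two copies of $\RR^3$. Then $S_{ij}/(x_ix_j)$ is a nonnegative supersolution of $\partial_t-D\Delta$ in $\RR^{N+4}$. The operator is uniformly parabolic on bounded sets, so the lower bound spreads inwards. We obtain
\[
S_{ij}\ge c\,x_ix_j\jx^{-N-2}\qquad\mbox{in the quadrant, for }3/4\le t\le1-\theta.
\]
Let $\Pi=c'(t-3/4)x_ix_j\jx^{-N}$ with $c'$ small. Then
\[
L\Pi\le Cc'D\,x_ix_j\jx^{-N-2}\le2DS_{ij}=LP.
\]
So $\mathsf s(t_k)(P-\Pi)\pm\Theta$ are supersolutions. They are nonnegative at $t=3/4$, and they vanish on the boundary of the quadrant and at infinity. Hence they stay nonnegative. At $t=1-\theta$ we have $\Pi\ge cP$, and the lemma follows.
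\end{proof}

\begin{lem}[Convergence of the scale]\label{conv}
Assume that $|\HH_k-I/N|\le C\tau_*^{\nu k}$, where $\nu>0$ and $\tau_*^\nu>1/2$. Then there is a King solution, independent of $\nu$ and with the same extinction time as $S$, such that $T-t_k\asymp\tau_*^k$ and
\begin{equation}\label{wconv}
|S-w_*|\le C\sigma^{\vartheta+\nu}\jy^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
Put $\xi=\tau_*^\nu$. Lemma \ref{contr} gives $\|S^k(\cdot,0)-\W_*\|\le C\xi^k$, and then
\[
\mathsf a_{k+1}/\mathsf a_k=a_*(1+O(\xi^k)),\qquad r_{k+1}/r_k=r_*(1+O(\xi^k)).
\]
The infinite products converge. Hence $\mathsf a_k=\mathsf a_\infty a_*^k(1+O(\xi^k))$ and $r_k=r_\infty r_*^k(1+O(\xi^k))$, and similarly for $\tau_k$ and for $T-t_k=(1-\theta)\sum_{l\ge k}\tau_l$.

Take the King solution with extinction time $T$ whose frames have amplitudes $\mathsf a_\infty a_*^k$ and radii $r_\infty r_*^k$. Its $k$-th frame starts at a time $t_k+O(\xi^k\tau_k)$. So at time $t_k$, in the $k$-th frame of $S$, it differs from $\W_*$ by $O(\xi^k)\jx^{2-N}$. This proves \eqref{wconv} at $t=t_k$. The maximum principle for \eqref{lin} extends it to $[t_k,t_{k+1}]$.
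\end{proof}

By Lemma \ref{round}, the hypothesis of Lemma \ref{conv} holds for some $\nu>0$.

\section{Shadowing by an ellipsoidal solution}\label{s4}
We now leave the symmetric class. Up to translations, rotations and scalings, there is one ellipsoidal solution for each quadratic polynomial with a positive nondegenerate maximum. So the family has as many parameters as a jet, and by \eqref{cone} these are the only directions that one step does not contract.

Fix a positive definite matrix $\HH^0$ of trace one. Choose $K>1$ so that the axes of $E_\HH$ satisfy $a_i^2\le Ka_j^2$ for all $\HH$ near $\HH^0$, and fix the constants of Subsection \ref{s32}.

A quadratic polynomial $p$ close to $q_{\HH^0}$ can be written as $p(x)=a\,q_\HH((x-x_p)/r)$. Let $S_p$ be the solution in $\RR^N$ with datum $a\W_\HH((x-x_p)/r)$. Its frames are centred at $x_p$.

\begin{prop}[Shadowing]\label{shadow}
For every small $\ep_3>0$ there is $\ep_2>0$ such that the following holds for small $m$. Let $w$ be a solution in $\Omega\supset B_{1/\ep_2}$ with $\|w_0-\W_{\HH^0}\|\le\ep_2$, the norm being computed on $B_{2\rho}$. Then there is $p$ with $|J(p-q_{\HH^0})|\le2\ep_3$ such that the difference $\eta_k$ between $w(t_k)$ and $S_p(t_k)$, written in the $k$-th frame of $S_p$, satisfies
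\begin{equation}\label{track}
\|\eta_k\|\le C_2\,\ep_3\,2^{-k}\qquad\mbox{for all }k\ge0.
\end{equation}
\end{prop}

\begin{proof}
Identify polynomials with their jets. Let $U_{-1}$ be the open ball of radius $2\ep_3$ about $q_{\HH^0}$, and define inductively
\[
U_k=\{p\in U_{k-1}:\ |J\eta_k(p)|<\ep_32^{-k}\}.
\]
The maximum principle bounds $S_p-S_{p'}$ by its initial values. By interior regularity, the frames and the jets $J\eta_k$ are then continuous in $p$. We prove by induction that
\begin{equation}\label{ind}
\overline{U_k}\subset U_{k-1},\qquad\deg(J\eta_k,U_k,0)\ne0,\qquad\mbox{\eqref{track} holds on }\overline{U_k}.
\end{equation}

\step1{The case $k=0$.}Take $\ep_2\le\ep_3^2$. On $\overline{U_{-1}}$ we have $J\eta_0=J(q_{\HH^0}-p)+O(\ep_3^2)$, which gives the first two claims. By \eqref{Lip} and the remark after it, $\|\eta_0\|\le C\ep_3$. We fix $C_2$ larger than this $C$ and than $2(C_1+1)$.

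\step2{The inductive step.}Let $p\in\overline{U_k}$. If $\ep_3$ is small, \eqref{track} shows that $w(t_k)$ satisfies \eqref{H} in the $k$-th frame, with the matrix $\HH_k$ of $S_p$. So \eqref{cone} applies.

In this frame, $\partial\Omega$ is at distance at least $4^k/(2\ep_2)$ from the origin, and $S_p\le C\jx^{2-N}$. Hence $\mathsf b\le C\ep_2^{1/2}2^{-k}$. We take $\ep_2$ so small that $C_1\theta^{-2}\mathsf b\le\ep_32^{-k-1}$, and we take $\delta<1/(2C_2)$.

On $\partial U_k$ we have $|\mathsf LJ\eta_k|\ge|J\eta_k|=\ep_32^{-k}$, whereas
\[
|J\eta_{k+1}-\mathsf LJ\eta_k|\le\delta C_2\ep_32^{-k}<\ep_32^{-k-1}.
\]
Thus $|J\eta_{k+1}|>\ep_32^{-k-1}$ on $\partial U_k$, which gives $\overline{U_{k+1}}\subset U_k$. By excision and a linear homotopy,
\[
\deg(J\eta_{k+1},U_{k+1},0)=\deg(\mathsf LJ\eta_k,U_k,0)\ne0.
\]
On $\overline{U_{k+1}}$, the second inequality in \eqref{cone} gives
\[
\|\eta_{k+1}\|\le(C_1+C_2/4+1)\,\ep_32^{-k-1}\le C_2\,\ep_32^{-k-1}.
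\]
This proves \eqref{ind}. The compact sets $\overline{U_k}$ are nested and nonempty, and any $p$ in their intersection satisfies \eqref{track}.
\end{proof}

\section{The relative error and the sharp rate}\label{s5}
In this section $m$ is small and fixed. Constants may depend on $m$ and on the solution, and $t$ is close to $T$.

\subsection{From potentials to the relative error}
\begin{lem}\label{rel}
Let $w$ be a solution in $\Omega$, possibly $\Omega=\RR^N$. Assume that, for some King solution centred at $x_*\in\Omega$ and some $\nu>0$,
\begin{equation}\label{hyp}
|w-w_*|\le C\sigma^{\vartheta+\nu}\jy^{-1/2},\qquad w\le C\sigma^\vartheta\jy^{2-N}.
\end{equation}
Then \eqref{main2} holds for some $\mu>0$.
\end{lem}

\begin{proof}
Take $x_*=0$, and set $\omega=G(\cdot,0)/\Gamma$.

\step1{Relative error of the potential.}By \eqref{BC1} with $h=\sigma$, we have $u\le C\sigma^\alpha\jy^{-(N-2)/m}$. For $|z|\le c|x|$, Harnack's inequality gives $G(x,z)=G(x,0)(1+O(|z|/|x|))$.

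The region $|z|\ge c|x|$ contributes at most $C\sigma^{\alpha+N\beta}|y|^{-1}G(x,0)$ to $w(x,t)$. Indeed, $u\le C\sigma^{\alpha+(N+1)\beta}|z|^{-N-1}$ there. For $x$ near $\partial\Omega$ we also use $\int G(x,z)\,dz\le CG(x,0)$. Therefore
\[
w=\Big(\int u\,dz+O\big(\sigma^{\alpha+N\beta}|y|^{-1}\big)\Big)G(x,0)\qquad\mbox{for }|y|\ge1.
\]
The same formula holds for $w_*$, with $\U$ and $\Gamma$ in place of $u$ and $G$.

Let $Y=\sigma^{-\nu'}$ with $\nu'>0$ small. For $|y|\le Y$, \eqref{hyp} gives $w=\omega w_*(1+O(1/Y))$. Evaluating both formulas at $|y|=Y$, we find $\int u=(1+O(1/Y))\int\U$. Hence $w=\omega w_*(1+O(\sigma^{\nu'}))$ in all of $\Omega$.

\step2{Differentiating in time.}We have $w_*\le C\sigma\U^m$ and $|\partial_t\U^m|\le C\U^m/\sigma$. Insert Step 1 in both sides of \eqref{BC1}, with $h=\sigma^{1+\nu'/2}$. This gives $v=\omega\,\U^m(1+O(\sigma^{\nu'/2}))$.
\end{proof}

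\subsection{The rate at which ellipsoids become round}
Since $\varrho\asymp1$ and $F^{1-m}$ decays fast, the minimum in \eqref{lambda} is attained, with $f>0$. The Euler--Lagrange equation is
\[
mF^{m-1}\Delta\phi=\beta y\cdot\nabla\phi-(\vartheta+\lambda_m)\phi .
\]
At infinity it is an integrable perturbation of Laplace's equation, so $f\asymp\jy^{-N-2}$ and $|y||f'|\le Cf$. It follows that
\[
\Theta_*:=\sigma^{\alpha+\lambda_m}f(|y|)\,x_ix_j
\]
solves $\partial_t\Theta_*=m\U^{m-1}\Delta\Theta_*$, and that $|\partial_t\Theta_*|\le C|\Theta_*|/\sigma$.

\begin{lem}\label{sharp}
Let $S$ be an ellipsoidal solution. Then $|g_j-g_i|\le C\sigma^{\alpha+\lambda_m}$. If $a_i\ne a_j$, then $|g_j-g_i|\ge c\,\sigma^{\alpha+\lambda_m}$ for $|y|\le1$. Moreover $\lambda_m>0$, and $\lambda_m\to0$ as $m\to0$.
\end{lem}

\begin{proof}
By Lemmas \ref{round}, \ref{conv} and \ref{rel}, $D=m\U^{m-1}(1+O(\sigma^\mu))$ in $\RR^N$ for $t\ge t'$, with some $t'<T$. We choose $t'$ in the second half of a step, so that \eqref{far} holds at $t'$. In the quadrant, $|L\Theta_*|\le C\sigma^{\mu-1}\Theta_*$. Hence, for large $C'$, the function $e^{-C'\sigma^\mu}\Theta_*$ is a supersolution and $e^{C'\sigma^\mu}\Theta_*$ is a subsolution. It suffices to compare $\Theta$ with $\Theta_*$ at time $t'$.

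The bound $|\Theta|\le Cx_ix_j\jx^{-N-2}$ follows from \eqref{far}, since $\Theta$ vanishes for radial functions. This proves the upper estimate.

Let $a_i>a_j$. By \eqref{g0}, $g_j-g_i\ge c\jx^{-N-2}$ at $t=0$. The function $g_j-g_i$ solves $\partial_t-D\Delta$ in $\RR^{N+4}$, so it stays positive. On $\overline{B_\rho}\times[0,t']$ it is continuous, hence bounded below. Outside $B_\rho$ we compare $\Theta$ with the harmonic function $c\,x_ix_j|x|^{-N-2}$. This gives $\Theta\ge c\,\Theta_*$ at time $t'$, and the lower estimate follows.

At the origin, the lower estimate gives $\mathsf s(t)\ge c\sigma^{\lambda_m}$ for any ellipsoid that is not a ball. By Lemma \ref{round}, $\lambda_m>0$.

Finally, normalize $F(0)=1$. Since $\W_*\in\X$ and $\vartheta\to1$, $F$ is H\"older continuous near $0$, uniformly in $m$. Test \eqref{lambda} with a fixed cutoff function $f$ supported near $0$, and rescale $y$ by $\sqrt m$. The weight converges to $e^{-|y|^2/4}$, and the quotient converges to $1$, the Ornstein--Uhlenbeck eigenvalue of $y_1y_2$. Hence $\limsup_{m\to0}\lambda_m\le0$.
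\end{proof}

\section{Conclusion: proof of Theorem \ref{main}}\label{s6}
\step1{Genericity.}The sets $\mathcal G$ and $\mathcal G'$ are open by Schauder estimates. For density, first make $u_0$ positive by adding a small constant, and let $x_0$ be a maximum point of $w_0$. Replace $w_0$ by $w_0+\epsilon\zeta$, where $\zeta\in C_c^\infty(\Omega)$ has a unique and nondegenerate maximum at $x_0$. We may choose $\zeta$ so that $D^2(w_0+\epsilon\zeta)(x_0)$ is not a multiple of the identity. For small $\epsilon$, the new datum $u_0-\epsilon\Delta\zeta$ belongs to $\mathcal G'$.

\step2{Entering the ellipsoidal regime.}Let $u_0\in\mathcal G$. Translate and rescale so that $x_0=0$ and $w_0(0)=u_0(0)=1$. The spatial scaling does not depend on $m$. The unit of time is $w_0(x_0)u_0(x_0)^{-m}$, which tends to $\max w_0$ as $m\to0$.

Put $\HH^0=-D^2w_0(0)$, and fix the constants of Section \ref{s4}. The datum satisfies \eqref{H} with $\ep=0$ and with some constant $\Lambda_0$ in place of $\Lambda$. Apply Proposition \ref{onestep}(a) with $\Lambda_0$ and a very small $\theta_1$. For small $m$, the rescaled solution $\theta_1^{-1}w(\sqrt{\theta_1}\,x,1-\theta_1+\theta_1t)$ satisfies the hypotheses of Proposition \ref{shadow}. All these choices are locally uniform in $u_0$.

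We obtain an ellipsoidal solution $S$, centred at a point $x_*$, that shadows $w$. By \eqref{track}, $S$ and $w$ have the same extinction time. In the normalized variables, $|x_*|\le C\sqrt{\theta_1}$ and $|T-1|\le C\theta_1$. Since $\theta_1$ can be taken arbitrarily small as $m\to0$, the last assertion of the theorem follows.

\step3{The relative error.}By Lemma \ref{sharp}, $|\HH_k-I/N|\le C\tau_*^{\lambda_mk}$, and $\tau_*^{\lambda_m}>3/4$ for small $m$. So Lemma \ref{conv} applies with $\nu=\lambda_m$. By \eqref{track} and the maximum principle,
\begin{equation}\label{wS}
|w-S|\le C2^{-k}\sigma^\vartheta\jy^{-1/2}=o(\sigma^{\vartheta+\lambda_m})\jy^{-1/2}\qquad\mbox{for }t_k\le t\le t_{k+1}.
\end{equation}
This gives the first bound in \eqref{hyp}, with $\nu=\lambda_m$. The second bound follows from Proposition \ref{onestep}(a), applied to $w$ at each step, because $w$ decreases in time. Lemma \ref{rel} now gives \eqref{main2}.

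\step4{The rate.}By \eqref{main2}, $u\asymp\U$ in a fixed ball about $x_*$. In that ball, the equations for $u$ and for $w-w_*$ are uniformly parabolic on cylinders of radius $R=c\,\sigma^\beta\jy$ and height $cR^2\U^{1-m}$. Interior estimates and \eqref{hyp} give
\begin{equation}\label{final}
|u-\U|=|\Delta(w-w_*)|\le C\sigma^{\alpha+\lambda_m}\jy^{-5/2}.
\end{equation}
Outside the ball, $u$ and $\U$ satisfy this bound separately, since both are $O(\sigma^\alpha|y|^{-4})$ and $|y|\ge c\,\sigma^{-\beta}$. This proves \eqref{main1}.

\step5{Sharpness.}Let $u_0\in\mathcal G'$. If $\ep_3$ is small, the ellipsoid defining $S$ is not a ball. Recall that $\Theta$ is the derivative of $S$ along a rotation. By Lemma \ref{sharp}, the oscillation of $S$ on $\{|y|=1\}$ is at least $c\,\sigma^{\vartheta+\lambda_m}$. Since $w_*$ is radial, \eqref{wS} gives
\[
\sup_{|y|=1}|w-w_*|\ge c\,\sigma^{\vartheta+\lambda_m}.
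\]
Let $e(t)=\sigma^{-\alpha-\lambda_m}\|u(t)-\U(t)\|_\infty$. By \eqref{final}, $|u-\U|\le Ce^{1/10}\sigma^{\alpha+\lambda_m}\jy^{-9/4}$. Near $x_*$, the function $w-w_*$ is the Green potential of $u-\U$ up to an error $O(\sigma^{\vartheta+(N-2)\beta})$. Hence
\[
c\,\sigma^{\vartheta+\lambda_m}\le Ce(t)^{1/10}\sigma^{\vartheta+\lambda_m}+C\sigma^{\vartheta+(N-2)\beta}.
\]
Since $\lambda_m<(N-2)\beta$ for small $m$, we conclude that $e(t)$ is bounded below as $t\to T$. \qed

\begin{thebibliography}{99}\small\itemsep0pt
\bibitem{Ak} G. Akagi, Rates of convergence to non-degenerate asymptotic profiles for fast diffusion via energy methods, \emph{Arch. Ration. Mech. Anal.} 247 (2023).
\bibitem{AIM} G. Akagi, N. Ikoma, Y. Maekawa, Optimal rate of convergence to nonradial asymptotic profiles for fast diffusion in thin annuli, arXiv:2611.39380.
\bibitem{BC} P. B\'enilan, M. G. Crandall, Regularizing effects of homogeneous evolution equations, in \emph{Contributions to Analysis and Geometry}, Johns Hopkins Univ. Press, 1981.
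\bibitem{BH} J. G. Berryman, C. J. Holland, Stability of the separable solution for fast diffusion, \emph{Arch. Ration. Mech. Anal.} 74 (1980).
\bibitem{BF0} M. Bonforte, A. Figalli, Total variation flow and sign fast diffusion in one dimension, \emph{J. Differential Equations} 252 (2012).
\bibitem{BF} M. Bonforte, A. Figalli, Sharp extinction rates for fast diffusion equations on generic bounded domains, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{BF2} M. Bonforte, A. Figalli, The Cauchy--Dirichlet problem for the fast diffusion equation on bounded domains, arXiv:2308.08394.
\bibitem{BGV} M. Bonforte, G. Grillo, J. L. V\'azquez, Behaviour near extinction for the fast diffusion equation on bounded domains, \emph{J. Math. Pures Appl.} 97 (2012).
\bibitem{CMS} B. Choi, R. J. McCann, C. Seis, Asymptotics near extinction for nonlinear fast diffusion on a bounded domain, \emph{Arch. Ration. Mech. Anal.} 247 (2023).
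\bibitem{DF} E. DiBenedetto, A. Friedman, Bubble growth in porous media, \emph{Indiana Univ. Math. J.} 35 (1986).
\bibitem{DKV} E. DiBenedetto, Y. Kwong, V. Vespri, Local space-analyticity of solutions of certain singular parabolic equations, \emph{Indiana Univ. Math. J.} 40 (1991).
\bibitem{Di} P. Dive, Attraction des ellipso\"{\i}des homog\`enes et r\'eciproques d'un th\'eor\`eme de Newton, \emph{Bull. Soc. Math. France} 59 (1931).
\bibitem{EE} V. M. Entov, P. I. Etingof, Bubble contraction in Hele-Shaw cells, \emph{Quart. J. Mech. Appl. Math.} 44 (1991).
\bibitem{FS} E. Feireisl, F. Simondon, Convergence for semilinear degenerate parabolic equations in several space dimensions, \emph{J. Dynam. Differential Equations} 12 (2000).
\bibitem{GK} V. A. Galaktionov, J. R. King, Fast diffusion equation with critical Sobolev exponent in a ball, \emph{Nonlinearity} 15 (2002).
\bibitem{GP} V. A. Galaktionov, L. A. Peletier, Asymptotic behaviour near finite-time extinction for the fast diffusion equation, \emph{Arch. Ration. Mech. Anal.} 139 (1997), 83--98.
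\bibitem{HP} M. A. Herrero, M. Pierre, The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$, \emph{Trans. Amer. Math. Soc.} 291 (1985).
\bibitem{Hu} G. Huisken, Flow by mean curvature of convex surfaces into spheres, \emph{J. Differential Geom.} 20 (1984).
\bibitem{JX} T. Jin, J. Xiong, Optimal boundary regularity for fast diffusion equations in bounded domains, \emph{Amer. J. Math.} 145 (2023), 151--219.
\bibitem{JX2} T. Jin, J. Xiong, Bubbling and extinction for some fast diffusion equations in bounded domains, \emph{Trans. Amer. Math. Soc. Ser. B} 10 (2023), 1287--1332.
\bibitem{K} J. R. King, Self-similar behaviour for the equation of fast nonlinear diffusion, \emph{Phil. Trans. Roy. Soc. London A} 343 (1993).
\bibitem{LSU} O. A. Lady\v{z}enskaja, V. A. Solonnikov, N. N. Ural'ceva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.
\bibitem{MZ} F. Merle, H. Zaag, Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$, \emph{Duke Math. J.} 86 (1997).
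\bibitem{PZ} M. A. Peletier, H. Zhang, Self-similar solutions of a fast diffusion equation that do not conserve mass, \emph{Differential Integral Equations} 8 (1995), 2045--2064.
\bibitem{SWZ} Y. Sire, J. Wei, Y. Zheng, Extinction behavior for the fast diffusion equations with critical exponent and Dirichlet boundary conditions, \emph{J. London Math. Soc.} 106 (2022).
\bibitem{V} J. L. V\'azquez, \emph{Smoothing and Decay Estimates for Nonlinear Diffusion Equations}, Oxford Univ. Press, 2006.
\end{thebibliography}
\end{document}
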